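# LYAPUNOV'S TRANSCENDENTAL CASE AND THE STABILITY OF PERIODIC SOLUTIONS OF PLANAR SYSTEMS

Claude

*Autonomous unpublished manuscript*

**Contents**

1. Introduction
2. Main result
3. Vanishing of the bifurcation functions
4. Comparison with the theorems of Lyapunov, Arnold and Moser
5. Degenerate resonances. Comparison with Bibikov's results
6. Stability of periodic solutions born from a cycle
7. Conclusion

## 1. Introduction

Let $\widetilde x$ be a $T$-periodic solution of the system
$$\dot x=X(t,x),\qquad x\in\mathbb R^2,\tag{1.1}$$
where $X$ is $T$-periodic in $t$ and extends to a complex neighbourhood of $\widetilde x$ as a continuous function holomorphic in $x$. Such solutions are born, for example, from a cycle of an autonomous system under small forcing,
$$\dot x=f(x)+\varepsilon g(t,x).\tag{1.2}$$
Makarenkov [1] used the Poincaré index to find them, even near degenerate cycles, and to separate saddles from solutions of index $+1$. The index cannot decide whether a solution with multipliers on the unit circle is stable. This paper is devoted to that question, which goes back to Lyapunov's memoir of 1892 [2, Ch. III].

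Let $\mathcal P$ be the period map of (1.1), with the fixed point $\widetilde x(0)$ moved to the origin. Suppose that the multipliers are $e^{\pm2\pi i\alpha}$ with $\alpha$ irrational. A formal change of variables brings $\mathcal P$ to the form
$$z\mapsto z\exp\Big(2\pi i\alpha+\sum_{k\ge1}(L_k+2\pi i\,\Omega_k)|z|^{2k}\Big),\qquad z\in\mathbb C,\quad L_k,\Omega_k\in\mathbb R.\tag{1.3}$$
Lyapunov showed that $\widetilde x$ is asymptotically stable if the first nonzero $L_k$ is negative, and unstable if it is positive. There remains the *transcendental case*:

$(C)$: $\quad L_k=0$ for all $k$.

For an equilibrium of an autonomous system, the analogous condition gives a centre, because the normalizing series can be chosen convergent. For periodic systems Lyapunov left the case open. The series may now diverge, even when there is an analytic first integral [17, 18]. Stability is known under each of the following stronger conditions.

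$(C_{AM})$: $\quad\mathcal P$ is area-preserving or reversible, and some $\Omega_k\ne0$ (Arnold [3], Moser [4, 5]; see also [6]).

$(C_R)$: $\quad L_k=\Omega_k=0$ for all $k$, and $\alpha$ is a Brjuno number (Rüssmann [7]; see also [8]).

Here $\alpha$ is a Brjuno number if the denominators $q_n$ of its convergents satisfy $\sum q_n^{-1}\log q_{n+1}<\infty$. Almost every number has this property.

The transcendental case is also the subject of Bibikov's papers [10], whose full texts were not available to us. The recent survey [11] treats it for reversible and conservative equations. We know of no proof of stability from $(C)$ and the twist condition alone.

We show that area preservation and reversibility are superfluous. Condition $(C)$ implies stability, except possibly when $\mathcal P$ is formally linearizable and $\alpha$ is not a Brjuno number. By a theorem of Yoccoz [9], this exception does occur.

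The proof uses two bifurcation functions of the rotation number, whose common zeros give invariant curves of $\mathcal P$. In the classical theory they vanish because of a conservation law or a symmetry. Condition $(C)$ says only that they are flat at $\alpha$. We prove that flatness forces them to vanish.

Several tools are borrowed. The bifurcation functions are Moser's modifying terms [5]; for maps see [12, 19]. The Newton step adapts that of Levi and Moser [13]. Complex rotation numbers, an idea of Kolmogorov developed by Arnold and Herman, are used as in [14]. The count of poles is in the spirit of the lemmas of Siegel and Brjuno. Marmi and Sauzin [15] proved other quasianalyticity properties in small divisor problems, notably uniqueness from values on sets of positive length. The closest precursors of Section 3 are Gonchar's approach to quasianalyticity by rational approximation and Krikorian's propagation of smallness in discs with holes [16].

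## 2. Main result

We say that $\widetilde x$ is *surrounded by invariant curves* if every neighbourhood of the origin contains an analytic Jordan curve which encircles the origin, is invariant under $\mathcal P$, and on which $\mathcal P$ is analytically conjugate to an irrational rotation. Small curves of this kind bound invariant domains. Hence such a solution is Lyapunov stable in both directions of time, and is not asymptotically stable.

**Theorem 2.1.** *Let $\alpha$ be irrational.*

*1) If $(C)$ holds and some $\Omega_k\ne0$, then $\widetilde x$ is surrounded by invariant curves and is therefore stable. The rotation numbers of these curves fill a set of one-sided density $1$ at $\alpha$.*

*2) If $\alpha$ is a Brjuno number, then $(C)$ alone implies that $\widetilde x$ is surrounded by invariant curves.*

*3) If $\alpha$ is not a Brjuno number, then some system (1.1) with multipliers $e^{\pm2\pi i\alpha}$ satisfies $(C)$ and has $\widetilde x$ unstable.*

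The new content is part 1), which has no arithmetic hypothesis. Parts 2) and 3) then follow with the help of [7, 8, 9].

We shall work in polar coordinates. Let $\mathbb T=\mathbb R/\mathbb Z$, and consider formal series $\sum_{j\ge0}a_j(\theta)r^j$ with real analytic coefficients on $\mathbb T$. Call a series *polar* if, for some $d\ge1$, each $a_j$ is a trigonometric polynomial of degree at most $dj$. A map
$$(\theta,r)\mapsto\big(\theta+\alpha+a(\theta,r),\ r(1+b(\theta,r))\big),\qquad a,b=O(r),\tag{2.1}$$
is called polar if $a$ and $b$ are. For fixed $d$ the polar series form a ring closed under translation and differentiation in $\theta$. By Taylor's formula, compositions and inverses of polar maps are therefore polar. A *change of variables* is a map (2.1) with $0$ in place of $\alpha$.

Part 1) will be deduced from the following theorem.

**Theorem 2.2.** *Let $F$ be a map (2.1), real analytic near $\mathbb T\times\{0\}$. Suppose that a formal change of variables $H$ satisfies*
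$$H\circ F\circ H^{-1}(\theta,r)=(\theta+\Omega(r),r),\qquad\Omega(r)=\alpha+cr^m+\dots,\quad c\ne0,\ m\ge1.$$
*Assume one of the following.*

*(D) There are $c_0,\tau>0$ such that $|\alpha-p/q|\ge c_0q^{-\tau}$ for all fractions $p/q\ne\alpha$. (Rational $\alpha$ is allowed.)*

*(P) The number $\alpha$ is irrational, and $F$ and $H$ are polar.*

*Then $F$ has analytic invariant graphs $r=\psi(\theta)>0$ arbitrarily close to $r=0$, on which it is analytically conjugate to irrational rotations. Their rotation numbers fill a set of one-sided density $1$ at $\alpha$.*

The proof needs several lemmas.

**Lemma 2.1.** *It suffices to prove Theorem 2.2 when $\Omega=\alpha+r^m$ and $F:(\theta,r)\mapsto(\theta_1,r_1)$ has the form*
$$r_1^m=r^m+\varphi(\theta,r),\qquad\theta_1=\theta+\alpha+r_1^m,\qquad\varphi=O(r^{100m}),\tag{2.2}$$
*where $\varphi$ is analytic, and is polar in case (P).*

*Proof.* Rescaling $r$, and reversing $\theta$ if necessary, we obtain $c=1$. Composing $H$ with $r\mapsto(\Omega(r)-\alpha)^{1/m}$ gives $\Omega=\alpha+r^m$. After conjugation by a long truncation of $H$,
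$$F=(\theta+\alpha+r^m,r)+O(r^{100m}).$$
Then $\theta-\theta\circ F^{-1}=\alpha+r^m(1+b)$ with $b=O(r^{99m})$. In case (P) the series $b$ is polar, with a larger $d$. Taking $r(1+b)^{1/m}$ as the new radial variable gives (2.2). The lemma is proved.

From now on $F$ has the form (2.2). For complex $\zeta$ with $0<|\zeta|<\rho_0$ put
$$\omega=\alpha+\zeta^m,\qquad\gamma=|\zeta|^{2m}.$$
The number $\rho_0$ is small and will be decreased finitely many times. Define
$$\mathcal D=\{\zeta:\ 0<|\zeta|<\rho_0,\ \ |\omega-l/k|\ge\gamma k^{-3}\text{ for all }k\ge1,\ l\in\mathbb Z\}.$$
Call a radius $\rho<\rho_0$ *good* if $t=\rho^m$ satisfies
$$\big|\,t-|l/k-\alpha|\,\big|\ge10t^2k^{-3}\qquad\text{for all }k\ge1,\ l\in\mathbb Z.$$

**Lemma 2.2.** *Every circle $|\zeta|=\rho$ of good radius lies in $\mathcal D$. The good radii, and their $m$-th powers, have density $1$ at $0$.*

*Proof.* The first claim is the triangle inequality. For small $t_0$ and given $k$, at most $6t_0k+1$ values of $l$ exclude any $t\in[t_0,2t_0]$. Each excludes a set of length at most $80t_0^2k^{-3}$. The total length is $O(t_0^2)$. The lemma is proved.

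Near $r=\zeta$ we use the coordinate $y=r^m-\zeta^m$, so that $r=r(y)=\zeta(1+y\zeta^{-m})^{1/m}$. Write $\varphi=\sum_k\varphi_k(r)e^{2\pi ik\theta}$ and introduce a complex parameter $\xi$ by
$$G(\theta,y)=\sum_{k\in\mathbb Z}\xi^{|k|+1}\varphi_k(r(y))e^{2\pi ik\theta}.$$
For $\xi=1$ we have
$$F(\theta,y)=(\theta+\omega+y+G,\ y+G),\qquad\det DF=1+G_y.\tag{2.3}$$

Let $\varphi$ be holomorphic and bounded for $|\operatorname{Im}\theta|<5\sigma$, $|r|<r_0$. The Schwarz lemma gives
$$|\varphi_k(r)|\le Ce^{-10\pi\sigma|k|}|r/r_0|^{n_k},$$
with $n_k=100m$ in case (D) and $n_k=50m+|k|/(2d)$ in case (P). Put $\kappa=2\pi\sigma$ and
$$R=e^\kappa\ \text{ in case (D)},\qquad R=|\zeta|^{-\eta},\ \ \eta=\tfrac1{4d},\ \text{ in case (P)}.$$
For small $\rho_0$ we have $R\ge e^\kappa$ in both cases. Summing the series gives
$$|G|\le C|\zeta|^{50m-1}\le\gamma^{24}\qquad\text{for }|\operatorname{Im}\theta|\le3\sigma,\ |y|\le\gamma,\ |\xi|\le R.\tag{2.4}$$

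For a $1$-periodic function $u(s)$, let $\langle u\rangle$ be its mean, and put
$$u^\pm(s)=u(s\pm\omega),\qquad\Delta u=u^+-u,\qquad\nabla u=u-u^-.$$
We look for $\mathbf u=(u,\lambda,\nu)$, where $\langle u\rangle=0$ and $\lambda,\nu$ are constants, such that
$$\begin{aligned}E&:=\Delta u-(1+\nu)\nabla u-G(s+u,\nabla u)-\lambda=0,\\ \chi&:=\langle\log J\rangle=0,\qquad\text{where }J=1+\nu+G_y(s+u,\nabla u).\end{aligned}\tag{2.5}$$
For $\xi=1$ and $K=(s+u,\nabla u)$, the first equation means that
$$K^+=F(K)+(\lambda+\nu\nabla u)\,(1,1).\tag{2.6}$$
Thus $K$ is an invariant curve if $\lambda=\nu=0$. The second equation fixes the normal multiplier of the curve at $1$, so that the only small divisors are $e^{2\pi ik\omega}-1$.

We now define a Newton step for (2.5). It will be used both for holomorphic functions and for formal series in $\xi$. Let $\Delta^{-1}h$ and $\nabla^{-1}h$ denote the zero-mean solutions of $\Delta w=h-\langle h\rangle$ and $\nabla w=h-\langle h\rangle$. Given an approximate solution $\mathbf u$, put
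$$\ell=1+u',\qquad\beta=\exp(\Delta^{-1}\log J),\qquad A=\frac{\ell}{\beta^+},\qquad B=\frac{\beta}{\ell\ell^-}.$$
For a function $h$ define, in turn,
$$\begin{gathered}\bar h=\frac{\langle Ah\rangle}{\langle A\rangle},\qquad W_0=\Delta^{-1}\big(A(h-\bar h)\big),\qquad W=W_0-\frac{\langle BW_0\rangle}{\langle B\rangle},\\ V_0=\nabla^{-1}(BW),\qquad V=V_0-\langle\ell V_0\rangle,\qquad Sh=\ell V.\end{gathered}$$
The operator $S$ is linear, $\langle Sh\rangle=0$, and
$$\beta^+=e^{-\chi}J\beta,\qquad W^+=W+A(h-\bar h),\qquad V^-=V-BW,\qquad V^+=V+B^+W^+.\tag{2.7}$$
Let $\Psi(w)=\langle(G_{y\theta}w+G_{yy}\nabla w)/J\rangle$, with the derivatives of $G$ taken at $(s+u,\nabla u)$. The Newton correction $\hat{\mathbf u}=(\hat u,\hat\lambda,\hat\nu)$ is
$$\hat\nu=\frac{\Psi(SE)-\chi}{\langle1/J\rangle+\Psi(S\nabla u)},\qquad h=\hat\nu\nabla u-E,\qquad\hat u=Sh,\qquad\hat\lambda=-\bar h.\tag{2.8}$$

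**Lemma 2.3.** *With $V,W$ corresponding to the function $h$ in (2.8),*
$$E(\mathbf u+\hat{\mathbf u})=VE'+(1-e^\chi)W/A+O_2,\qquad\chi(\mathbf u+\hat{\mathbf u})=O_2,$$
*where $O_2$ denotes the Taylor remainders, which are of second order in $\hat u,\nabla\hat u,\hat\nu$.*

*Proof.* The derivative of $E$ with respect to $u$ is $\mathcal Lw=\Delta w-J\nabla w-G_\theta w$. Differentiating $E$ in $s$ gives $\mathcal L\ell=E'$. Hence, by (2.7),
$$\mathcal L(\ell V)=VE'+\ell^+\Delta V-J\ell^-\nabla V=VE'+\frac{W^+-e^\chi W}{A}=VE'+h-\bar h+\frac{(1-e^\chi)W}{A}.$$
Substitution into $E+\mathcal L\hat u-\hat\nu\nabla u-\hat\lambda$ gives the first formula. The first-order approximation to the new $\chi$ is $\chi+\hat\nu\langle1/J\rangle+\Psi(\hat u)$, which vanishes by (2.8). The lemma is proved.

Let $\|u\|_a$ be the supremum norm in the strip $|\operatorname{Im}s|<a$. Put
$$\|u\|_a^*=\|u\|_{a+|\operatorname{Im}\omega|},\qquad|\mathbf u|_a=\|u\|_a^*+|\lambda|+|\nu|.$$

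**Lemma 2.4.** *If $\rho_0$ is small, then for $\zeta\in\mathcal D$ and $|\xi|<R$ system (2.5) has a solution with $|\mathbf u|_\sigma\le\gamma^2$. It is holomorphic in $\xi$, vanishes at $\xi=0$, and is real for real $\zeta,\xi$.*

*Proof.* Put $\gamma_j=\gamma^{(3/2)^j}$, $\sigma_j=\sigma(1+2^{-j})$ and $\delta_j=2^{-j}\sigma/10$. We may assume $|\operatorname{Im}\omega|<\sigma/2$. The constants $C$ below do not depend on $j,\zeta,\xi$.

On $\mathcal D$ we have $|e^{2\pi ik\omega}-1|\ge\gamma/(Ck^2)$ for $k\ne0$. Therefore, with a loss $\delta_j$ in the width of the strip, each of $\Delta^{-1}$, $\nabla^{-1}$ and $d/ds$ has norm at most $C\gamma^{-1}\delta_j^{-3}\le\gamma_j^{-2}$. By (2.4), the derivatives of $G$ of order at most three are $O(\gamma^{21})$ for $|\operatorname{Im}\theta|\le5\sigma/2$, $|y|\le\gamma/2$.

Start from $\mathbf u_0=0$ and iterate (2.8). We prove by induction that
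$$\|E(\mathbf u_j)\|_{\sigma_j}+|\chi(\mathbf u_j)|\le\gamma_j^{20},\qquad|\mathbf u_{j+1}-\mathbf u_j|_{\sigma_{j+1}}\le\gamma_j^{15}.$$
The first inequality holds for $j=0$. Assume it for $j$, and assume both inequalities for all $i<j$. Then $|\mathbf u_j|_{\sigma_j}\le2\gamma^{15}$.

The increments of $u$ and of $\log J$ at step $i$ are $O(\gamma_i^{15})$. Hence those of $\ell$, $\ell^\pm$ and $\log\beta$ are $O(\gamma_{i+1}^{-2}\gamma_i^{15})=O(\gamma_i^{12})$ in the strip of width $\sigma_{i+1}-\delta_{i+1}\ge\sigma_j-\delta_j$. Initially $\ell=1$ and $\log\beta=O(\gamma^{19})$. Summing the increments and using (2.7), we find that $\ell,\ell^\pm,J,\beta,\beta^+,A,B,B^+$ all differ from $1$ by less than $\gamma$ in the strip of width $\sigma_j-\delta_j$.

Relations (2.7) continue and bound the shifts of $W$ and $V$. Consequently, for every $h$,
$$\|W\|_{\sigma_{j+1}}+\|V\|^*_{\sigma_{j+1}}+\|Sh\|^*_{\sigma_{j+1}}\le C\gamma_j^{-4}\|h\|_{\sigma_j}.$$
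The functional $\Psi$ involves only real $s$. To estimate it we may use the fixed loss $\delta_0$, which gives $|\Psi(Sh)|\le C\gamma^{17}\|h\|_\sigma$. So the denominator in (2.8) has modulus at least $1/2$.

It follows that $\hat\nu,h,\hat\lambda$ are $O(\gamma_j^{20})$, and that $W,V,\hat u$ are $O(\gamma_j^{16})$ in the norms just displayed. This gives the second inequality. By Lemma 2.3 the new errors are $O(\gamma_j^{32})$, which is less than $\gamma_{j+1}^{20}=\gamma_j^{30}$. The induction is complete.

The iterates converge uniformly. Each of them is holomorphic in $\xi$, zero at $\xi=0$ and real for real $\zeta,\xi$, so the limit has these properties too. The lemma is proved.

Write the solution as $\mathbf u=\sum_{n\ge1}\xi^n(u_n,\lambda_n,\nu_n)$. Cauchy's inequality gives
$$|\lambda_n(\zeta)|,\ |\nu_n(\zeta)|\le R^{-n},\qquad\zeta\in\mathcal D.\tag{2.9}$$

**Lemma 2.5.** *The functions $\lambda_n,\nu_n$ extend meromorphically to $|\zeta|<\rho_0$. They have poles only at points $\zeta\ne0$ where $\omega$ is a reduced fraction $p/q$ with $q\le n$. The order of such a pole is at most $9n/q$.*

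*Proof.* Let $\mathcal R$ be the ring of series $\sum_{n\ge0}\xi^nh_n(s)$ in which $h_n$ is a trigonometric polynomial of degree at most $n$, with coefficients meromorphic in $|\zeta|<\rho_0$. All derivatives $\partial_\theta^i\partial_y^jG(s,0)$ belong to $\mathcal R$, are $O(\xi)$, and have no poles except at $\zeta=0$.

The terms of order $n$ in (2.5) express $(\Delta-\nabla)u_n-\lambda_n$ and $\nu_n$ through terms of lower order. The operator $\Delta-\nabla$ multiplies $e^{2\pi iks}$ by $-4\sin^2\pi k\omega$. So (2.5) has a unique formal solution with $\mathbf u=O(\xi)$ and $\langle u\rangle=0$, and its components lie in $\mathcal R$. For $\zeta\in\mathcal D$ the same recursion shows that it is the Taylor series of the solution in Lemma 2.4.

Its $n$-th term can have poles only at $\zeta=0$ and where $k\omega\in\mathbb Z$ for some $1\le k\le n$. Since $\mathcal D$ accumulates at $0$, (2.9) excludes a pole of $\lambda_n$ or $\nu_n$ at $0$.

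Now fix $\zeta_0\ne0$ with $\omega(\zeta_0)=p/q$. For $a\ge3/q$ and $c\in\{0,1,2,3\}$, let $\mathcal R(a,c)\subset\mathcal R$ consist of the series whose $n$-th term has at $\zeta_0$ a pole of order at most $\max(0,an-c)$, for every $n$. This bound is superadditive in $n$, so $\mathcal R(a,c)$ is a ring. It is closed under shifts, means and $d/ds$. It is also closed under substitution of series that are $O(\xi)$ into power series with coefficients in $\mathcal R(a,c)$.

The divisor $e^{2\pi ik\omega}-1$, $k\neq0$, vanishes at $\zeta_0$ only when $q$ divides $k$, and then simply. Hence $\Delta^{-1}$ and $\nabla^{-1}$ raise the pole order by at most one, and only in terms with $n\ge q$, for which $an-c\ge0$. Thus they map $\mathcal R(a,c)$ into $\mathcal R(a,c-1)$ for $c\ge1$.

Suppose that an approximate solution $\mathbf u=O(\xi)$ lies in $\mathcal R(a,3)$ and has $E,\chi=O(\xi^N)$. All denominators in the Newton step are $1+O(\xi)$. We find in turn
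$$\beta,A,B\in\mathcal R(a,2),\qquad SE,\ S\nabla u\in\mathcal R(a,0).$$
Therefore $\hat\nu$, $\hat\lambda$ and $\hat u=\hat\nu S\nabla u-SE$ lie in $\mathcal R(a,0)$. They are $O(\xi^N)$, so they also lie in $\mathcal R(a+3/N,3)$. By Lemma 2.3 the new errors are $O(\xi^{2N})$.

Begin with the terms of the formal solution of order less than $q$. They have no pole at $\zeta_0$, so we may take $N=q$ and $a=3/q$. The iterates converge formally to the formal solution, and $a$ never exceeds
$$\frac3q+\frac3q\Big(1+\frac12+\frac14+\dots\Big)=\frac9q.$$
The lemma is proved.

From now on $\xi=1$. We call $\lambda(\zeta)=\sum\lambda_n(\zeta)$ and $\nu(\zeta)=\sum\nu_n(\zeta)$ the *bifurcation functions*.

**Lemma 2.6.** *For every $n$, both bifurcation functions are $O(|\zeta|^n)$ as $\zeta\to0$ in $\mathcal D$.*

*Proof.* Fix $n$. Let $(\Theta,\varrho)$ be a truncation of $H$ so long that, with $I=\varrho^m$,
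$$I\circ F=I+O(r^{n+m}),\qquad\Theta\circ F=\Theta+\alpha+I+O(r^{n+m}).$$
We have $\partial_y=(mr^{m-1})^{-1}\partial_r$. The Jacobian $\partial(\Theta,I)/\partial(\theta,y)$ is therefore analytic in $(\theta,r)$ and equals $1+O(r)$. Let $Y$ be its logarithm. The chain rule and (2.3) give
$$\log(1+G_y)=Y-Y\circ F+O(r^n).$$
Moreover, for $|y|\le\gamma$,
$$(\partial_\theta+\partial_y)I=1+O(|\zeta|),\qquad(\partial_\theta+\partial_y)Y=O(|\zeta|^{-m}).$$

For small $\zeta$ the functions $I(K)$ and $Y(K)$ are holomorphic in the strip $|\operatorname{Im}s|\le|\zeta|^m$. Their means are thus unchanged by the shift $s\mapsto s+\omega$. Put $w=\lambda+\nu\nabla u$. By (2.6),
$$\big\langle w\,(1+O(|\zeta|))\big\rangle=\langle I(K^+)-I(F(K))\rangle=\langle I(K)-I(F(K))\rangle=O(|\zeta|^n).$$
Since $|\nabla u|\le\gamma$, it follows that
$$|\lambda|+\sup_{\mathbb R}|w|\le C\gamma|\nu|+C|\zeta|^n.$$
In the same way,
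$$\langle\log(1+G_y(K))\rangle=\langle Y(K^+)-Y(F(K))\rangle+O(|\zeta|^n)=O\big(|\zeta|^{-m}\sup_{\mathbb R}|w|+|\zeta|^n\big).$$
Because $\chi=0$, the left side equals $-\nu(1+o(1))$. Hence $|\nu|\le C|\zeta|^m|\nu|+C|\zeta|^{n-m}$, and so $\nu$ and $\lambda$ are $O(|\zeta|^{n-m})$. As $n$ is arbitrary, the lemma is proved.

Theorem 3.1 below shows that properties (2.9), Lemma 2.5 and Lemma 2.6 force a function to vanish at all small good radii. With it we can finish the proofs.

*Proof of Theorem 2.2.* By Theorem 3.1, $\lambda(\rho)=\nu(\rho)=0$ for all small good $\rho$. By (2.6), the real analytic curve
$$\theta=s+u(s),\qquad r=(\rho^m+\nabla u(s))^{1/m}$$
is then invariant, and $F$ acts on it by $s\mapsto s+\alpha+\rho^m$. This rotation is irrational because $\rho$ is good. By Lemma 2.4 the curve is a graph on which $r=\rho(1+o(1))$. The density statement follows from Lemma 2.2. The theorem is proved.

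*Proof of Theorem 2.1.* 1) Choose a linear coordinate $z=re^{2\pi i\theta}$ in which $\mathcal P(z)=e^{2\pi i\alpha}z+O(|z|^2)$. The coefficient of $r^j$ in $\mathcal P(z)/z$, for $j\ge1$, is a trigonometric polynomial of degree at most $j+2\le3j$. So $\mathcal P$ becomes an analytic polar map (2.1). For the same reason the formal transformation to (1.3), chosen tangent to the identity, is polar. Under $(C)$ it gives $\Omega(r)=\alpha+\sum\Omega_kr^{2k}$. Theorem 2.2 applies, in case (P).

2) By 1) we may assume that all $\Omega_k$ vanish, so that $\mathcal P$ is formally linearizable. We use the theorem of Rüssmann and Raissy [7, 8] in the following case: a formally linearizable holomorphic germ of $(\mathbb C^2,0)$ with eigenvalues $e^{\pm2\pi i\alpha}$, where $\alpha$ is a Brjuno number, is holomorphically linearizable. Thus $\Phi\circ\mathcal P=D\mathcal P(0)\Phi$ for a holomorphic $\Phi$ tangent to the identity. On $\mathbb R^2$ the map $\operatorname{Re}\Phi$ satisfies the same equation. Hence $\mathcal P$ is real analytically conjugate to a rotation.

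3) The germ $z\mapsto e^{2\pi i\alpha}z+z^2$ is formally linearizable, so it satisfies $(C)$. By Yoccoz's theorem [9] it is not holomorphically linearizable. It is therefore unstable: otherwise the averages $n^{-1}\sum_{k<n}e^{-2\pi ik\alpha}\mathcal P^k$ would form a normal family, and any limit would linearize it.

To realize this germ as a period map, take a smooth $\psi$ equal to $0$ near $t=0$ and to $1$ near $t=T$. Put $h_t(z)=e^{2\pi i\alpha\psi(t)}z+\psi(t)z^2$, and extend $X=\dot h_t\circ h_t^{-1}$ periodically. The theorem is proved.

## 3. Vanishing of the bifurcation functions

This section uses only function theory. We keep the notation $\omega,\mathcal D,R,\kappa,\eta$, and the assumption on $\alpha$ made in case (D) or (P).

**Theorem 3.1.** *Let $\Lambda_n$, $n\ge1$, be meromorphic in $|\zeta|<\rho_0$, with poles as in Lemma 2.5 and with $|\Lambda_n|\le R^{-n}$ on $\mathcal D$. Suppose that $\Lambda=\sum\Lambda_n$ is $O(|\zeta|^N)$ on $\mathcal D$ for every $N$. Then $\Lambda(\rho)=0$ for all sufficiently small good $\rho$.*

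Multiplying by a constant, we may assume that
$$\sum_{n>Q}|\Lambda_n|\le R^{-Q}\le e^{-\kappa Q}\qquad\text{on }\mathcal D,\text{ for all integers }Q\ge0.\tag{3.1}$$
Put $\Lambda^Q=\sum_{n\le Q}\Lambda_n$. Then $|\Lambda|\le1$ and $|\Lambda^Q|\le1$ on $\mathcal D$. For good $\rho$ let $M(\rho)=\max_{|\zeta|=\rho}|\Lambda|$.

We first turn flatness into a quantitative bound on some small circles. We then carry this bound outwards, losing so little that it becomes $\exp(-c/|\omega-\alpha|)$. This rate is strong enough to force $\Lambda$ to vanish.

**Lemma 3.1.** *There are $\delta\in(0,m]$ and arbitrarily small good radii $\rho$ with $M(\rho)\le\exp(-\rho^{-\delta})$.*

*Proof.* *Case (P).* Let $Q+1$ be a large denominator of a convergent of $\alpha$. Then $|q\alpha-p|>1/(2Q+2)$ for $1\le q\le Q$. Hence $\Lambda^Q$ has no poles in $|\zeta|\le\rho_Q:=(2Q)^{-2/m}$. The maximum principle, applied with a good radius in $[\rho_Q/2,\rho_Q]$, gives $|\Lambda^Q|\le1$ for $|\zeta|\le\rho_Q/2$.

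By flatness and (3.1), $\Lambda^Q=O(|\zeta|^{\eta Q})$ on $\mathcal D$. So $\Lambda^Q$ vanishes at $0$ to order at least $\eta Q$. For good $\rho\in[\rho_Q/8,\rho_Q/4]$ the Schwarz lemma gives
$$M(\rho)\le2^{-\eta Q}+e^{-\kappa Q}.$$
Since $Q$ is comparable to $\rho^{-m/2}$, we may take $\delta=m/3$.

*Case (D).* Put $a=\tau/m$ and $\rho_n=cn^{-a}$, with $c>0$ small. Then $\Lambda_n$ has no poles in $|\zeta|\le2\rho_n$. As above, $|\Lambda_n|\le e^{-\kappa n}$ for $|\zeta|\le\rho_n$. Let $T_N\Lambda_n$ be its Taylor polynomial of degree $N-1$ at $0$. Then
$$|\Lambda_n-T_N\Lambda_n|\le(N+1)e^{-\kappa n}(|\zeta|/\rho_n)^N\qquad\text{on }\mathcal D.$$
For $|\zeta|\le\rho_n$ this follows from Cauchy's inequalities and the Schwarz lemma. For $|\zeta|>\rho_n$ it follows by bounding the two terms separately.

Summing over $n$, we see that on $\mathcal D$ the function $\Lambda$ differs from a polynomial of degree less than $N$ by at most $(CN^a|\zeta|)^N$, with $C$ independent of $N$. By flatness the polynomial is zero. The choice $N=\lfloor(eC|\zeta|)^{-1/a}\rfloor$ gives $|\Lambda|\le e^{-N}$. So any positive $\delta<\min(m,1/a)$ will do. The lemma is proved.

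Fix $Z\ge4$ so large that
$$\vartheta:=\frac{\log2}{4\log(8Z)}\ge Z^{-\delta/2},\tag{3.2}$$
and put $I_j=[Z^{-j},2Z^{-j}]$.

**Lemma 3.2.** *There are $\epsilon,U_0,j_0>0$ with the following property. Let $j\ge j_0$ and $U_0\le U\le\epsilon Z^{jm}$. If $M(\rho')\le e^{-U}$ for some good $\rho'\in[Z^{-j-1},Z^{-j})$, then $M(\rho)\le e^{-\vartheta U}$ on a set of good radii filling at least half of $I_j$.*

*Proof.* Put $Q=\lceil U/\kappa\rceil$, which is at most $2U/\kappa$ if $U_0\ge\kappa$. Choose a good $\rho''\in[4Z^{-j},8Z^{-j}]$ and put $t=(\rho'')^m$. Let $\zeta_1,\dots,\zeta_N$ be the poles of $\Lambda^Q$ in $|\zeta|<\rho''$, repeated according to their orders.

To bound $N$, list in increasing order the reduced fractions $p/q$ with $q\le Q$ and $0<|p/q-\alpha|<t$. The distance from $p/q$ to the next one is at least $1/(qQ)$. Hence
$$\sum\frac1q\le2tQ+\frac1{q(t)},$$
where $q(t)$ is the least denominator of a fraction other than $\alpha$ within distance $t$ of $\alpha$. Each fraction gives $m$ points $\zeta$, so
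$$N\le9mQ\Big(2tQ+\frac1{q(t)}\Big).$$
Here $tQ\le2\cdot8^m\epsilon/\kappa$, and $q(t)\to\infty$ as $t\to0$. Taking $\epsilon$ small and $j_0$ large, we ensure that $20N\le\vartheta U$.

Let $\Pi(\zeta)=\prod_{i=1}^N\frac{\zeta-\zeta_i}{2\rho''}$. In the disc $|\zeta|\le\rho''$ we have $|\Pi|\le1$, and $\Pi\Lambda^Q$ is holomorphic. This product is bounded by $1$ on $|\zeta|=\rho''$ and by $2e^{-U}$ on $|\zeta|=\rho'$. For $\rho\in I_j$,
$$\frac{\log(\rho''/\rho)}{\log(\rho''/\rho')}\ge4\vartheta.$$
Hadamard's three circles theorem therefore gives $|\Pi\Lambda^Q|\le2e^{-4\vartheta U}$ on $|\zeta|=\rho$.

On that circle
$$-\log|\Pi|\le\sum_{i=1}^N\log\frac{2\rho''}{\big|\rho-|\zeta_i|\big|}.$$
Each summand is nonnegative, and its mean over $\rho\in I_j$ is less than $5$. By Chebyshev's inequality, the sum is at most $20N\le\vartheta U$ on three quarters of $I_j$. For large $j_0$ the good radii also fill three quarters of $I_j$. On the intersection of these two sets,
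$$M(\rho)\le2e^{-3\vartheta U}+e^{-U}\le e^{-\vartheta U},$$
provided $U_0$ is large. The lemma is proved.

*Proof of Theorem 3.1.* Increase $j_0$ so that $\epsilon Z^{j_0m}\ge U_0$, and fix $j\ge j_0$. By Lemma 3.1 there are arbitrarily large $k$ for which $[Z^{-k-1},Z^{-k})$ contains a good radius with $M\le\exp(-Z^{k\delta})$. Put
$$U_i=\min\big(Z^{(k+i)\delta/2},\ \epsilon Z^{im}\big),\qquad j\le i\le k,$$
and take $k$ so large that $U_j=\epsilon Z^{jm}$. Then every $U_i$ is at least $U_0$, and $U_k\le Z^{k\delta}$. By (3.2), $U_{i-1}\le Z^{-\delta/2}U_i\le\vartheta U_i$.

Since $I_i\subset[Z^{-i},Z^{-i+1})$, we can apply Lemma 3.2 successively for $i=k,k-1,\dots,j$, with $U=U_i$. We conclude that, for every $j\ge j_0$,
$$\log M(\rho)\le-\vartheta\epsilon Z^{jm}\quad\text{on a set of good radii filling half of }I_j.\tag{3.3}$$

Now regard $\Lambda$ as a function of $\omega$, using the branch $0\le\arg\zeta\le\pi/m$. It is continuous on $\mathcal D$ and holomorphic in the interior of $\mathcal D$. For small $h>0$ let $\mathcal B$ be the disc $|\omega-\alpha-ih|<h$. On its closure $\operatorname{Im}\omega\ge|\omega-\alpha|^2$, so $\overline{\mathcal B}\setminus\{\alpha\}$ corresponds to a subset of $\mathcal D$.

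The $m$-th powers of the radii in (3.3) form a set of length at least $Z^{-jm}/2$. For large $j$, the points of $\partial\mathcal B$ whose distance from $\alpha$ lies in this set form a set of at least the same length. They contribute at most $-\vartheta\epsilon/2$ to $\int_{\partial\mathcal B}\log|\Lambda|\,|d\omega|$. These sets are disjoint for different $j$, and $|\Lambda|\le1$. So the integral equals $-\infty$. A nonzero bounded holomorphic function in a disc has an integrable logarithm of its boundary modulus. Hence $\Lambda=0$ in $\mathcal B$.

Finally, let $\rho$ be small and good, and put $t=\rho^m$, $\omega_0=\alpha+t$. In the triangle $|\operatorname{Re}\omega-\omega_0|<\operatorname{Im}\omega<t/2$ we have
$$|\omega-l/k|\ge|\omega_0-l/k|/\sqrt2\ge4t^2k^{-3}\ge|\omega-\alpha|^2k^{-3}.$$
So the triangle corresponds to a subset of $\mathcal D$. For small $t$ it meets $\mathcal B$. Therefore $\Lambda$ vanishes in the triangle and, by continuity, at its vertex $\omega_0$. The theorem is proved.

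## 4. Comparison with the theorems of Lyapunov, Arnold and Moser

Theorem 2.1 makes Lyapunov's sufficient conditions necessary.

**Corollary 4.1.** *Let $\alpha$ be a Brjuno number, or let $\alpha$ be irrational with some $\Omega_k\ne0$. Then $\widetilde x$ is unstable if and only if there is a first nonzero $L_k$ and it is positive. It is asymptotically stable if and only if there is a first nonzero $L_k$ and it is negative. In particular, $\widetilde x$ is stable if every neighbourhood of the origin contains another periodic orbit of $\mathcal P$.*

*Proof.* If some $L_k\ne0$, then in truncated normal coordinates $|z|$ is strictly monotone along small nonzero orbits. This gives Lyapunov's two cases and excludes small periodic orbits. Otherwise Theorem 2.1 applies. The corollary is proved.

Thus instability and asymptotic stability are both detected by a finite jet. In a finite-parameter family, a single finite jet decides every case.

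**Corollary 4.2.** *Consider the systems $\dot x=A(t)x+\sum_{i=1}^Nc_iX_i(t,x)$ of type (1.1), where $X_i=O(|x|^2)$ and the linear part has multipliers $e^{\pm2\pi i\alpha}$ with $\alpha$ a Brjuno number. There is $k_0$ such that the signs of $L_1,\dots,L_{k_0}$ decide the stability of the zero solution for all $c\in\mathbb R^N$. The set of stable parameters is semialgebraic.*

*Proof.* Choose the normalizing transformation without resonant terms. Then the $L_k$ are polynomials in $c$. By Hilbert's basis theorem, finitely many of them generate the ideal of all of them. Now apply Corollary 4.1. The corollary is proved.

The theorems of Arnold and Moser need exact area preservation, an intersection property, or exact reversibility. By Theorem 2.1 the formal versions suffice. Indeed, $(C)$ holds if $\mathcal P$ preserves a smooth positive density up to terms flat at the origin. It also holds if $\mathcal P$ is formally conjugate to its inverse, since inversion changes the sign of the first nonzero $L_k$.

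**Example 4.1.** The $C^\infty$ map
$$z\mapsto z\big(1+e^{-1/|z|^2}\big)e^{2\pi i(\alpha+|z|^2)}$$
satisfies $(C)$ and has $\Omega_1=1$, yet the origin repels. So analyticity is essential in Theorem 2.1, although it is not in Moser's theorem.

## 5. Degenerate resonances. Comparison with Bibikov's results

The transcendental case also occurs when the multipliers are roots of unity. In suitable polar coordinates, an iterate of the period map often takes the form
$$\theta_1=\theta+a(\theta)r^m+O(r^{m+1}),\qquad r_1=r+b(\theta)r^{m+1}+O(r^{m+2}),\tag{5.1}$$
where $m\ge1$ and $a$ has no zeros. This is so, for example, if $\mathcal P^q$ is tangent to the identity and the lowest homogeneous part of $\mathcal P^q-\mathrm{id}$ is nowhere radial.

**Theorem 5.1.** *For a real analytic map $F$ of the form (5.1), one of the following holds.*

*1) There is an analytic function $I=I_1(\theta)r+O(r^2)$, with $I_1>0$, such that $I\circ F-I=c(\theta)r^n+O(r^{n+1})$ for some $n$, where $c$ has no zeros. The circle $r=0$ then attracts or repels all nearby points with $r>0$.*

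*2) The conclusion of Theorem 2.2 holds, with $\alpha=0$.*

*Proof.* There are a constant $c_1$ and a periodic analytic function $h$ with $ah'+b=c_1$. If $c_1\ne0$, then 1) holds with $I=e^hr$. If $c_1=0$, take $e^hr$ as the radial variable, so that $b=0$. Then reparametrize $\theta$ to make $a$ constant.

Suppose that $r_1=r+b_j(\theta)r^{m+j}+\dots$ with $j\ge2$. The substitution $r\mapsto r+h(\theta)r^j$ replaces $b_j$ by $b_j+ah'$. So we can replace $b_j$ by its mean $c_j$. If $c_j\ne0$, we obtain 1). Otherwise we pass to $j+1$.

If all $c_j$ vanish, a formal change of variables gives $r_1=r$. Substitutions $\theta\mapsto\theta+h(\theta)r^j$, for $j=1,2,\dots$, then make the coefficient of $r^{m+j}$ in $\theta_1-\theta$ constant, in the same way. Theorem 2.2 applies, since (D) holds for $\alpha=0$ with $\tau=1$. The theorem is proved.

**Example 5.1.** Consider the periodically perturbed oscillator
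$$\ddot x+x^{2n-1}=\Phi(t,x,\dot x),\qquad n\ge2,$$
where $\Phi$ is analytic in $(x,\dot x)$ and contains only monomials $x^i\dot x^j$ with $i+nj\ge2n$. Put $x=r\cos\phi$ and $\dot x=r^n\sin\phi$, with $\phi=2\pi\theta$. Then
$$\dot\phi=-r^{n-1}\frac{\cos^{2n}\phi+n\sin^2\phi}{\cos^2\phi+n\sin^2\phi}+O(r^n),\qquad\dot r=O(r^n).$$
The period map has the form (5.1) with $m=n-1$. Hence *if all the Lyapunov constants $c_j$ vanish, the zero solution is stable*. Bibikov and his coauthors established stability for reversible and for conservative perturbations; see [11], where the problem is traced to Lyapunov's work of 1893. Neither assumption is needed here.

## 6. Stability of periodic solutions born from a cycle

We return to system (1.2), with $f$ and $g$ analytic in $x$ in the sense of Section 1. Solutions with nonreal multipliers have index $+1$. Their local behaviour can now be classified without assuming hyperbolicity.

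**Theorem 6.1.** *Let $\widetilde x_\varepsilon$, $0<\varepsilon<\varepsilon_0$, be a continuous family of $T$-periodic solutions of (1.2) with nonreal multipliers. Suppose that it converges, as $\varepsilon\to0$, to a nonconstant $T$-periodic solution of $\dot x=f(x)$. Then for almost every $\varepsilon$ exactly one of the following holds: $\widetilde x_\varepsilon$ is asymptotically stable; it is asymptotically stable in reversed time; it is surrounded by invariant curves.*

*Proof.* Since $1$ is not a multiplier, the family is analytic in $\varepsilon$ by the implicit function theorem. The argument $2\pi\alpha(\varepsilon)\in(0,\pi)$ of a multiplier is then analytic too. The limiting cycle has the multiplier $1$, so $\alpha(\varepsilon)\to0$. Thus $\alpha(\varepsilon)$ is not constant, and it is a Brjuno number for almost every $\varepsilon$.

Fix such an $\varepsilon$. If the multipliers lie off the unit circle, or some $L_k\ne0$, one of the first two alternatives holds. Otherwise Theorem 2.1 gives the third. The theorem is proved.

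## 7. Conclusion

For planar analytic periodic systems with multipliers $e^{\pm2\pi i\alpha}$, $\alpha$ irrational, the vanishing of all Lyapunov quantities implies stability whenever some twist coefficient is nonzero. It implies stability for all systems with the given $\alpha$ exactly when $\alpha$ is a Brjuno number. Stability also holds in the transcendental case for resonant maps of the form (5.1). We have not treated systems with additional multipliers inside the unit circle, or resonant points that cannot be brought to the form (5.1).
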